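\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=false]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\A{\mathbb{A}}
\def\cB{\mathcal{B}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cO{\mathcal{O}}
\def\cR{\mathcal{R}}
\def\cW{\mathcal{W}}
\def\gA{\mathfrak{A}}
\def\gB{\mathfrak{B}}
\def\gC{\mathfrak{C}}
\def\ga{\mathfrak{a}}
\def\sL{\mathsf{L}}
\def\sS{\mathsf{S}}
\def\p{\partial}
\def\vt{\vartheta}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\ad}{ad}

\begin{document}
\pagestyle{plain}

\title{Fourier transform and middle convolution for conformal blocks of $\cW_N$-algebras}
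\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Fourier transform of ordinary differential operators lifts to conformal blocks of the principal $\cW$-algebras of type $A$. At every shifted level $\psi\neq 0,1$, it gives explicit isomorphisms between spaces of blocks of $\cW_N$ and of $\cW_M$ on $\mathbb{P}^1$, with regular or irregular singularities. We deduce that Katz's middle convolution acts on blocks with nonresonant semi-degenerate insertions of arbitrary type. It changes the rank, and it preserves the connection up to an explicit scalar factor. For example, the $\cW_N$ blocks of $N+K$ minimal semi-degenerate fields coincide with the $\cW_K$ blocks of $N+K$ such fields. The proofs use a description of the dual of $\cW_N$ by spherical rational Cherednik algebras, and a stationary phase formula for these algebras.
\end{abstract}

\maketitle

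\section{Introduction}

Let $\cW_N$ be the tensor product of a Heisenberg algebra with the principal $\cW$-algebra $\cW^{\psi-N}(\mathfrak{sl}_N,f_{\rm prin})$. Fateev and Lukyanov \cite{FL} constructed it as the vertex algebra generated by the coefficients of a differential operator
$$L(t,\p)=\p^N+U_1(t)\p^{N-1}+\dots+U_N(t).$$
Its conformal blocks on $\mathbb{P}^1$ are the building blocks of Toda field theory, and they are compared with instanton partition functions in the Alday-Gaiotto-Tachikawa correspondence. They can be regarded as a quantization of the differential operators of order $N$ with prescribed singularities.

\subsection{Relations between different ranks}
Linshaw \cite{L} proved that the algebras $\cW^{\psi-N}(\mathfrak{sl}_N,f_{\rm prin})$, $N\geq 3$, arise as one-parameter quotients of a single vertex algebra $\cW(c,\lambda)$. In terms of $\kappa=\psi/(\psi-1)^2$, they lie over
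$$c=(N-1)\Big(1-\frac{N(N+1)}{\kappa}\Big),\qquad \lambda=\frac{\kappa}{(N-2)(4\kappa-N(N+2))}.$$
He also found all isomorphisms between the simple quotients for two different ranks $N$ and $K$. Away from the critical level and from $c=0,-2$, they occur only when $\psi^{\pm1}=(N+K)/N$. So all ranks share one operator product algebra, but the vertex algebras meet only at isolated levels.

Differential operators of different orders are related in a much more flexible way. The Fourier transform $t\mapsto\p$, $\p\mapsto -t$ exchanges the order of an operator with its degree. Katz's middle convolution \cite{Ka}, which is built from two Fourier transforms, changes the order of a Fuchsian operator and keeps its singular points. Together with elementary operations it generates an action of a Kac-Moody Weyl group, which organizes the theory of Fuchsian equations \cite{CB,Os}. It is natural to ask whether these operations survive quantization. This is not visible from the operator product expansion (OPE), which treats $t$ and $\p$ in entirely different ways.

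\subsection{Main result}
We show that they do survive, for every $\kappa\neq0$. The first step is a description of $\cW_N$ in which $t$ and $\p$ have equal standing. Let $A_n$ be the algebra generated by the symmetric polynomials in $t_1,\dots,t_n$ and the Calogero-Moser operator
\begin{equation}\label{eq:CM}
H_n=\sum_i\p_i^2-2\kappa\sum_{i<j}(t_i-t_j)^{-2}.
\end{equation}
This is the spherical rational Cherednik algebra of $S_n$. It does not depend on $N$. To a conformal block we attach the differential operators
$$\sL_n=\langle L(t_1,\p_1)\cdots L(t_n,\p_n)\rangle,\qquad n\geq0.$$
Theorem \ref{thm:dual} says that a sequence $(\sL_n)$ arises in this way if and only if $\sL_n$ lies in a localization of $A_n$ and has leading term $\p_1^N\sL_{n-1}$.

The algebra $A_n$ has a Fourier automorphism $\phi$. In Section \ref{sec:fourier} we define the \emph{type} $\tau$ of a block. It records the conditions imposed on $L$ at the singular points, which may be irregular, and it determines a polynomial $p(t)$ that clears the poles of $L$. Each type for $\cW_N$ has a Fourier transform $\phi\tau$, which is a type for some $\cW_M$. Our main result, Theorem \ref{thm:fourier}, is that
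$$X_n\mapsto\phi(X_n),\qquad X_n=p(t_1)\cdots p(t_n)\,\sL_n,$$
is an isomorphism from the $\cW_N$ blocks of type $\tau$ to the $\cW_M$ blocks of type $\phi\tau$. Thus all correlation functions of currents in one theory are expressed through those of the other. The difficulty is that $\phi$ acts on all $n$ variables together, whereas the conditions at a singular point involve one variable at a time. It is overcome by a stationary phase formula for $A_n$, Theorem \ref{thm:phase}.

\subsection{Middle convolution and dualities}
A Fuchsian block is labeled by a Riemann scheme, that is, by a partition of $N$ and a list of exponents at each singular point $z_1,\dots,z_r,\infty$. The partition $(1,\dots,1)$ corresponds to a Verma module, and the other partitions to semi-degenerate fields. Theorem \ref{thm:mc} states that two nonresonant schemes which are related by middle convolution have isomorphic spaces of blocks. The isomorphism is
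$$X_n\mapsto Y_n^{-d-\mu}X_nY_n^{\mu},$$
where $Y_n\in A_n$ is the Calogero-Moser integral with symbol $y_1\cdots y_n$, and $d$ is the drop in rank. After multiplication by an explicit product of powers of the $z_i-z_j$, it identifies the horizontal sections. In particular, we obtain the following.
\begin{enumerate}
\item The $\cW_N$ blocks of $N+K$ minimal semi-degenerate fields coincide with the $\cW_K$ blocks of $N+K$ such fields. Unlike the coincidences of \cite{L}, this holds for all $\psi\neq0,1$. For $K=2$, it identifies the $\cW_N$ blocks of $N+2$ such fields with general Virasoro blocks.
\item The reflections in the Weyl groups of $E_6$, $E_7$ and $E_8$ lift to isomorphisms between spaces of three-point blocks of $\cW_3$, $\cW_4$ and $\cW_6$.
\item For a rigid scheme with generic exponents, all correlation functions of currents are given by a closed product formula.
\end{enumerate}
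Our blocks are those of universal modules, defined by linear relations on a generating vector. We do not study their simple quotients. For irregular types, we treat the connection only in the directions of the positions $z_i$ and their Fourier images.

Several ingredients are taken from earlier work. Proch\'azka \cite{Pr} observed that correlation functions of Miura operators are Calogero Hamiltonians. Gaiotto, Rap\v{c}\'ak and Zhou \cite{GR,GRZ} developed the relation with Cherednik algebras, and the map $\rho$ of Section \ref{sec:main} is a case of their meromorphic coproduct. The new point in Theorem \ref{thm:dual} is that \emph{every} such sequence comes from $\cW_N$. Our description of Fuchsian singularities, and the rule by which exponents transform, are those of Oshima \cite{Os}. The idea that a multivariable Fourier transform yields Weyl group symmetries of deformed symmetric powers appears in work of Rains \cite{Ra}.

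Dualities of this kind are known for isomonodromy equations \cite{Ha} and for connections of Knizhnik-Zamolodchikov type \cite{TV,Re}. For $\cW$-algebras, related spectral dualities have been proposed in physics; see for example \cite{NZ}. The case $N=K=2$ of (1) corresponds to the Regge-Okamoto symmetry of four-point Virasoro blocks \cite{ILT,Eb}. An $E_6$ symmetry of the three-point constants of $\mathfrak{sl}_3$ Toda theory was proposed in \cite{MP}. Statement (2) concerns the blocks and not these constants.

\subsection{Organization}
Section \ref{sec:W} recalls the algebras $\cW_N$ and their correlation functions. In Section \ref{sec:cher} we describe the correlation functions by Cherednik algebras. In Section \ref{sec:main} we prove the stationary phase formula. Section \ref{sec:fourier} contains the main theorem, and Section \ref{sec:conn} treats the connection. In Section \ref{sec:mc} we construct the middle convolution, and in Section \ref{sec:app} we derive the dualities listed above.

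\section{$\cW$-algebras and correlation functions}\label{sec:W}

We fix $\kappa\neq0$ and write $\kappa=\psi/(\psi-1)^2$. We use \cite{FBZ} as a general reference for vertex algebras.

\subsection{The Miura realization}
Let $\cH$ be the Heisenberg algebra with OPE $J(t)J(s)\sim\kappa(t-s)^{-2}$, and let $J_1,\dots,J_N$ be the generators of $\cH^{\otimes N}$. Define fields $U_k$ of weight $k$ by
\begin{equation}\label{eq:miura}
L(t,\p)=(\p+J_1(t))\cdots(\p+J_N(t))=\sum_{k=0}^NU_k(t)\p^{N-k}.
\end{equation}

\begin{thm}[\cite{FL,AM}]\label{thm:free}
The fields $U_1,\dots,U_N$ freely generate a vertex subalgebra $\cW_N\subseteq\cH^{\otimes N}$, which is isomorphic to $\cH\otimes\cW^{\psi-N}(\mathfrak{sl}_N,f_{\rm prin})$.
\end{thm}

In particular, the dimension of the weight space $\cW_N[w]$ is the number of multisets of pairs $(a,k)$, with $a\geq0$ and $1\leq k\leq N$, such that $\sum(a+k)=w$. With the convention $U_2=0$ for $N=1$, the conformal vector is
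\begin{equation}\label{eq:T}
T=\frac1\kappa\Big(\frac12:\!U_1U_1\!:-\,U_2+\frac{N-1}{2}\,\p U_1\Big).
\end{equation}

\subsection{Correlation systems}
Let $C\subseteq\A^1$ be a nonempty Zariski open set, and let $C^{(n)}$ be the complement of the diagonals in $C^n$. A \emph{correlation system} for $\cW_N$ on $C$ is a collection of multilinear maps
$$(a_1,\dots,a_n)\mapsto\langle a_1(t_1)\cdots a_n(t_n)\rangle\in\cO(C^{(n)}),\qquad a_i\in\cW_N,\quad n\geq0,$$
with three properties. It is symmetric in the pairs $(a_i,t_i)$. An insertion of the vacuum can be omitted. Finally, the Laurent expansion in $t_1-t_2$ is $\langle(Y(a_1,t_1-t_2)a_2)(t_2)\cdots a_n(t_n)\rangle$.

Suppose that $0\in C$, and put $\xi(a)=\langle a(0)\rangle$. By iterating the OPE, we see that the expansion of $\langle a_1(t_1)\cdots a_n(t_n)\rangle$ at the origin is
\begin{equation}\label{eq:formal}
\xi\big(Y(a_1,t_1)\cdots Y(a_n,t_n)1\big)\in\C[[t_1,\dots,t_n]][(t_i-t_j)^{-1}].
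\end{equation}
So correlation systems on $C$ are the same as linear forms $\xi$ on $\cW_N$ for which all the series \eqref{eq:formal} come from $\cO(C^{(n)})$. It is enough to require this when the $a_i$ are among the $U_k$, since the other series are Laurent coefficients of these along diagonals.

A correlation system is therefore determined by the $S_n$-invariant differential operators
$$\sL_n=\sum_{k_1,\dots,k_n}\langle U_{k_1}(t_1)\cdots U_{k_n}(t_n)\rangle\,\p_1^{N-k_1}\cdots\p_n^{N-k_n},\qquad \sL_0=\langle1\rangle.$$

\section{Cherednik algebras and the dual of $\cW_N$}\label{sec:cher}

Let $A_n(C)$ be the algebra of differential operators on $C^{(n)}$ generated by $\cO(C^n)^{S_n}$ and the operator \eqref{eq:CM}. We write $A_n=A_n(\A^1)$, so $A_0=\C$ and $A_1$ is the Weyl algebra. Up to conjugation by a power of the discriminant, $A_n$ is the spherical Cherednik algebra of \cite{EG}. We shall prove the few facts about it that we need. We grade $A_n$ by $\deg t_i=1$ and $\deg\p_i=-1$, and we denote the symbol of $\p_i$ by $y_i$.

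\subsection{A local description}
For $n\geq2$, put $x=t_1-t_2$ and $s=(t_1+t_2)/2$. Let $\cR_0$ be the algebra of differential operators in $s,t_3,\dots,t_n$ with coefficients in $\C(s,t_3,\dots,t_n)[[x^2]]$. Let $\cR$ be generated by $\cR_0$ and
$$\vt=x\p_x,\qquad h=\p_x^2-\kappa x^{-2}.$$
The next lemma is a form of the well-known principle that Cherednik algebras are determined in codimension one \cite{Et}.

\begin{lemma}\label{lem:local}
An $S_n$-invariant differential operator on $C^{(n)}$ lies in $A_n(C)$ if and only if its Laurent expansion at $x=0$ lies in $\cR$. For $n\leq1$ there is no condition. The associated graded algebra of $A_n(C)$ for the order filtration is $\cO(C^n)[y_1,\dots,y_n]^{S_n}$.
\end{lemma}

\begin{proof}
Let $A'$ be the algebra of invariant operators satisfying the condition. It contains the generators of $A_n(C)$, because $H_n\in2h+\cR_0$. For $f\in\cR_0$ we have
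$$[\vt,f]=xf_x,\qquad[h,f]=2x^{-1}f_x\,\vt+f_{xx},$$
and also $[h,\vt]=2h$ and $\vt^2=x^2h+\vt+\kappa$. Hence $\cR$ is spanned over $\cR_0$ by the elements $h^j$ and $\vt h^j$. Their symbols are regular at $x=0$ and have distinct degrees in the symbol of $\p_x$. So the symbol of any element of $A'$ is regular along $t_1=t_2$. By symmetry, it lies in $\cO(C^n)[y]^{S_n}$.

On the other hand, $(\ad H_n)^b\sum_it_i^{a+b}$ has symbol a nonzero multiple of $\sum_it_i^ay_i^b$. These sums generate $\C[t,y]^{S_n}$ by a theorem of Weyl \cite{We}. Therefore every element of $\cO(C^n)[y]^{S_n}$ that is homogeneous in $y$ is the symbol of an element of $A_n(C)$. Induction on the order gives $A'=A_n(C)$.
\end{proof}

We note two consequences. First, an element of $A_n(C)$ whose coefficients have poles only on the diagonals lies in $A_n$. Second, if $z\notin C$ and $\alpha\in\C$, conjugation by $\prod_i(t_i-z)^\alpha$ preserves $A_n(C)$. Indeed, it changes $H_n$ by an invariant first order operator which is regular on $C^n$.

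\subsection{The dual of $\cW_N$}
When an operator in $n-1$ variables occurs next to one in $n$ variables, we let it act on $t_2,\dots,t_n$. Call a sequence $\sL_n\in A_n(C)$, $n\geq0$, \emph{monic of order $N$} if $\sL_n-\p_1^N\sL_{n-1}$ has order less than $N$ in $\p_1$, for all $n\geq1$.

\begin{thm}\label{thm:dual}
The map $\langle\cdots\rangle\mapsto(\sL_n)$ is an isomorphism from the space of correlation systems for $\cW_N$ on $C$ to the space of monic sequences of order $N$ in the algebras $A_n(C)$.
\end{thm}

\begin{proof}
We begin with a linear form $\xi$ supported on one weight space $\cW_N[w]$. It defines a system on $\A^1$, for which $\sL_n(\xi)$ is homogeneous of degree $w-nN$. We claim that $\sL_n(\xi)\in A_n$. If $N=1$, the OPE of $J$ gives
$$\sL_n=(\p_1\p_2+\kappa x^{-2})\,\sL_{n-2}(t_3,\dots,t_n)+G,$$
where $G$ is regular along $x=0$, is invariant under $x\mapsto-x$, and has order at most one in $\p_x$. Thus $G\in\cR$. Since $\p_1\p_2+\kappa x^{-2}=\frac14\p_s^2-h$, the claim follows from Lemma \ref{lem:local}. For general $N$, extend $\xi$ to $\cH^{\otimes N}[w]$ and write it as a sum of tensor products of homogeneous forms. By \eqref{eq:miura}, $\sL_n(\xi)$ is then a sum of products of $N$ operators of the kind just considered. This proves the claim.

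Let $\mathcal{S}_w$ be the space of monic sequences in the $A_n$ with $\deg\sL_n=w-nN$. We have obtained a map $\cW_N[w]^*\to\mathcal{S}_w$. It is injective because the $U_k$ generate $\cW_N$. Filter $\mathcal{S}_w$ by the first index $n$ such that $\sL_n\neq0$. This operator has order less than $N$ in each $\p_i$. By Lemma \ref{lem:local}, its symbol is a combination of symmetrized monomials
$$\prod_{i=1}^nt_i^{a_i}y_i^{N-k_i},\qquad 1\leq k_i\leq N,\qquad\sum_i(a_i+k_i)=w.$$
Summing over $n$ and using Theorem \ref{thm:free}, we get $\dim\mathcal{S}_w\leq\dim\cW_N[w]$. Hence $\cW_N[w]^*\cong\mathcal{S}_w$ for all $w\in\Z$.

Now let $C$ be arbitrary. After a translation we may assume $0\in C$. Given a correlation system, write its linear form as a sum of homogeneous components $\xi_w$. For each $n$, choose a symmetric polynomial $f$, invertible on $C^n$, such that $f\sL_n$ has poles only on the diagonals. Then $f\sL_n$ has finitely many homogeneous components. Each is a component of $\sum_{w\geq0}f\sL_n(\xi_w)$, and so lies in $A_n$. Thus $\sL_n\in A_n(C)$.

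Conversely, let $(\sL_n)$ be monic. Write $\sL_n=f^{-1}a$ with $a\in A_n$, and expand $f^{-1}$ at the origin. For each $w$, the components of degree $w-nN$ form an element of $\mathcal{S}_w$, which comes from a form $\xi_w$. For $\xi=\sum_w\xi_w$ and generators $a_i$, the series \eqref{eq:formal} are the expansions of the coefficients of $\sL_n$. So $\xi$ defines a correlation system on $C$ with the given sequence.
\end{proof}

\begin{remark}
The algebra $\cR$ does not involve $N$. The OPEs of all the $\cW_N$ at a fixed $\kappa$ are therefore expressed by one condition on $L(t_1,\p_1)L(t_2,\p_2)$. This is the form of the universality of \cite{L} that we shall use.
\end{remark}

For $N=1$, the vacuum form gives an element $Y_n\in A_n$. Conjugating it by $\exp(z\sum t_i)$, we obtain by Wick's theorem the elements
\begin{equation}\label{eq:Y}
Y_n(z)=\sum_{\pi}\ \prod_{\{i,j\}\in\pi}\frac{\kappa}{(t_i-t_j)^2}\prod_{i\text{ unmatched}}(\p_i+z)\in A_n[z],
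\end{equation}
where $\pi$ runs over the partial matchings of $\{1,\dots,n\}$. In particular, $Y_n=Y_n(0)$.

\section{Main construction}\label{sec:main}

In this section we write $t=t_1$ and $\p=\p_1$. We compare the expansion of an element of $A_n$ for large $\p$ with the expansion of its Fourier transform for large $t$. The result is an analogue of the stationary phase formula \cite{Ma}, and is close in spirit to the bispectrality of Calogero-Moser operators \cite{CV}.

\subsection{Step 1: The Fourier automorphism}
We recall the construction from \cite{BEG}. Put
$$D_+=\tfrac12\ad\textstyle\sum_it_i^2,\qquad D_-=\tfrac12\ad H_n.$$
Then $[D_-,D_+]$ is the degree operator. The derivation $D_+$ lowers the order, so it is locally nilpotent. By Lemma \ref{lem:local}, a nonzero homogeneous element of $A_n$ of order $j$ has degree at least $-j$. If $f$ is a homogeneous symmetric polynomial of degree $r$, then $D_-^jf$ has order at most $j$ and degree $r-2j$, so it vanishes for $j>r$. Hence $D_-$ is locally nilpotent as well, and $SL_2$ acts on $A_n$ by automorphisms. Set
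$$\phi=e^{D_+}e^{D_-}e^{D_+}.$$
Then $\phi^2=(-1)^{\deg}$, and on $A_1$ we have $\phi(t)=\p$ and $\phi(\p)=-t$.

For $f$ as above, $D_+f=0$, so $\phi(f)=D_-^rf/r!$. This is the unique element of $A_n$ of degree $-r$ with symbol $f(y)$. Therefore
\begin{equation}\label{eq:phi}
\phi\Big(\sum_it_i^2\Big)=H_n,\qquad\phi\Big(\prod_i(t_i+z)\Big)=Y_n(z).
\end{equation}

\subsection{Step 2: Two expansions}
Expansion at $t=\infty$ defines a homomorphism
$$\rho:A_n\to A_{n-1}[\p]((t^{-1})),$$
as one checks on the generators. Let
$$\sigma=(\phi\otimes\phi)\circ\rho\circ\phi^{-1}:A_n\to A_{n-1}[t]((\p^{-1})).$$
Here the first tensor factor acts on $t,\p$ and the second on $A_{n-1}$. Since $\rho$ commutes with $(-1)^{\deg}$, we have
\begin{equation}\label{eq:swap}
\sigma\phi=(\phi\otimes\phi)\rho,\qquad\rho\phi=(\phi\otimes\phi)\sigma.
\end{equation}

Put $g(z)=\prod_{j\geq2}(t_j-z)$ and $G(z)=(t-z)g(z)$. Separating the index $1$ in \eqref{eq:Y} gives
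$$\rho(Y_n(z))=(\p+z)Y_{n-1}(z)+\kappa t^{-2}\frac{d}{dz}Y_{n-1}(z)+O(t^{-3}),$$
and all terms after the first have degree at most $n-2$ in $z$ and do not involve $\p$. Since $\phi^{-1}G(z)=(-1)^nY_n(z)$, it follows from \eqref{eq:phi} that
\begin{equation}\label{eq:sigma}
\sigma(H_n)=\p^2+H_{n-1},\qquad\sigma(G(z))=G(z)+\sum_{k\geq2}B_k(z)\p^{-k}.
\end{equation}
Here $B_k\in A_{n-1}[z]$ has degree at most $n-2$ in $z$, and $B_2=-\kappa\,dg/dz$.

\subsection{Step 3: The stationary phase formula}
Let $\cD=\cO((\A^1)^{(n)})[\p_2,\dots,\p_n]$. The ring of pseudodifferential operators $\cD((\p^{-1}))$ contains both $A_n$ and $\sigma(A_n)$.

\begin{thm}\label{thm:phase}
There is an element $\Omega=1+\sum_{k\geq1}\omega_k\p^{-k}$, with $\omega_k\in\cD$, such that
$$a=\Omega\,\sigma(a)\,\Omega^{-1}\qquad\text{for all }a\in A_n.$$
Moreover, $\omega_k=O(t^{-1})$ as $t\to\infty$, and $\omega_1=\kappa\sum_{j\geq2}(t_j-t)^{-1}$.
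\end{thm}

We need the following version of the Poincar\'e lemma. Let $e_1,\dots,e_n$ be the elementary symmetric polynomials.

\begin{lemma}\label{lem:poincare}
Suppose that $d_1,\dots,d_n\in\cD$ satisfy $[d_r,e_s]=[d_s,e_r]$. Then there exist $\beta\in\cD$ and a function $\gamma$ such that $d_r=[\beta,e_r]+\gamma\,\p e_r/\p t$ for all $r$.
\end{lemma}

\begin{proof}
Let $m$ be the largest order of the $d_r$. The matrix $(\p e_r/\p t_i)$ is invertible away from the diagonals. So the symbols of order $m$ of the $d_r$ can be written as $\sum_ib_i\,\p e_r/\p t_i$, with $b_i$ homogeneous of degree $m$ in $y_2,\dots,y_n$. The hypothesis implies that the $n\times n$ matrix $(\p b_i/\p y_j)$ is symmetric. Its first column is zero. Hence $b_1$ is independent of $y$, and $b_j=\p b/\p y_j$ for $j\geq2$, where $b=\sum_{j\geq2}y_jb_j/(m+1)$.

Choose $\beta$ with symbol $b$, and replace $d_r$ by $d_r-[\beta,e_r]$. This preserves the hypothesis. If $m>0$, then $b_1=0$ and the order drops. If $m=0$, what remains is $b_1\,\p e_r/\p t$.
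\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:phase}]
We first treat the symmetric polynomials. Suppose that a conjugate of $\sigma$ sends each $e_r$ to $e_r+d_r\p^{-k}+O(\p^{-k-1})$, where $k\geq2$. By \eqref{eq:sigma}, this holds for $\sigma$ itself with $k=2$. The images of the $e_r$ commute, so Lemma \ref{lem:poincare} applies to the $d_r$. Conjugation by
$$1+\frac{\gamma}{k-1}\,\p^{1-k}-\beta\p^{-k}$$
removes the terms $d_r\p^{-k}$. The product of these elements over all $k$ converges to an element $\Omega$ with $G(z)\Omega=\Omega\,\sigma(G(z))$.

With $\omega_0=1$, the coefficient of $\p^{-k}$ in this identity reads
$$[G(z),\omega_k]+(k-1)\,\omega_{k-1}\,g(z)=\sum_{j=0}^{k-2}\omega_jB_{k-j}(z).$$
Since $t$ is central in $\cD$, we may put $z=t$. As $G(t)=0$, we obtain
\begin{equation}\label{eq:rec}
(k-1)\,\omega_{k-1}=\sum_{j=0}^{k-2}\omega_j\,B_{k-j}(t)\,g(t)^{-1}.
\end{equation}
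The case $k=2$ gives the formula for $\omega_1$. The polynomial $g$ has degree $n-1$, so $B_k(t)g(t)^{-1}=O(t^{-1})$. The estimate for $\omega_k$ follows by induction. The same computation without the $B_k$ shows that
\begin{equation}\label{eq:commutant}
\text{if $R=O(\p^{-1})$ commutes with $e_1,\dots,e_n$, then $R=0$.}
\end{equation}

It remains to treat $H_n$. By \eqref{eq:sigma},
$$\Omega\,\sigma(H_n)\,\Omega^{-1}=\p^2+H_{n-1}-2\frac{\p\omega_1}{\p t}+O(\p^{-1})=H_n+R,\qquad R=O(\p^{-1}).$$
Every triple commutator of $H_n$ with symmetric polynomials vanishes. The map $a\mapsto\Omega\sigma(a)\Omega^{-1}$ is a homomorphism fixing these polynomials, so the same holds for $R$. Three applications of \eqref{eq:commutant} give $R=0$.
\end{proof}

\section{The Fourier transform of conformal blocks}\label{sec:fourier}

\subsection{Boundary conditions}
We use the following completions of the Weyl algebra:
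$$\cE=\C[t]((\p^{-1})),\qquad\cE_z=\C[[t-z]]((\p^{-1})),\qquad\cE'=\C[\p]((t^{-1})),$$
and $\cF=\cF_0[t,\p]$, where $\cF_0=\C[[t^{-1},\p^{-1}]]$. The map $\phi$ exchanges $\cE$ and $\cE'$ and preserves $\cF$. We write $\cE^{<m}$ and $\cE_z^{<m}$ for the elements of order less than $m$.

A \emph{boundary condition of order $N$} is a coset $\gA=P+\ga\subseteq\cE$ such that
\begin{enumerate}
\item $P\in p(t)\p^N+\cE^{<N}$ for a nonzero polynomial $p$;
\item $\ga$ is a left $\C[t]$-module with $\cE^{<b}\subseteq\ga\subseteq\cE^{<N}$ for some $b$;
\item $\gA$ is stable under left and right multiplication by $1+\cE^{<0}$.
\end{enumerate}
Since $\cE^{<0}P\subseteq\ga$, we have $p^{N-b}\cE^{<N}\subseteq\ga$. Let $\gA_z$ be the closure of $\gA$ in $\cE_z$. It is stable under $1+\cE_z^{<0}$ on both sides. By the Chinese remainder theorem, an element of $\cE$ lies in $\gA$ if and only if it lies in $\gA_z$ for all $z\in\C$. If $p(z)\neq0$, then $\gA_z$ prescribes only the leading term.

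Let $M,N\geq1$. A \emph{type} of bidegree $(M,N)$ is a triple $\tau=(\gA,\gB,\gC)$ of the following kind. The coset $\gA$ is a boundary condition of order $N$. The coset $\gB\subseteq\cE'$ is such that $\phi\gB$ is a boundary condition of order $M$. Finally, $\gC$ is a coset of a closed subspace of finite codimension in $t^M\p^N\cF_0$, and is stable under $1+t^{-1}\p^{-1}\cF_0$ on both sides. Then
$$\phi\tau=(\phi\gB,\phi\gA,\phi\gC)$$
is a type of bidegree $(N,M)$. Informally, $\gA$ controls the singularities at finite points, $\gB$ the slopes at most $1$ at infinity, and $\gC$ the larger slopes.

Let $P+\ga$ be any of the above cosets. Let $X$ be a series with coefficients in a vector space $V$, and let $v\in V$. We write
$$X\in(P+\ga)\otimes v$$
if $\ell(X)-\ell(v)P\in\ga$ for every linear form $\ell$ on $V$.

\subsection{Conformal blocks}
Let $\tau$ be a type, with $p$ as above. Given a correlation system for $\cW_N$ on $\{p\neq0\}$, put
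$$X_n=p(t_1)\cdots p(t_n)\,\sL_n.$$
We expand $X_n$ in $t=t_1$, with coefficients in the algebra $V$ of rational differential operators in $t_2,\dots,t_n$. The system is a \emph{conformal block of type $\tau$} if the following hold for all $n\geq1$.
\begin{enumerate}
\item For each $z\in\C$, the expansion of $X_n$ at $t=z$ lies in $\gA_z\otimes X_{n-1}$.
\item The expansion of $X_n$ at $t=\infty$ lies in $\gB\otimes X_{n-1}$ and in $\gC\otimes X_{n-1}$.
\end{enumerate}
We denote the space of these blocks by $\cB(\tau)$.

\begin{remark}
The condition at $z$ is a set of linear relations among the modes of the $U_k$. It says that a vector $v_z$ with $p(t)L(t,\p)v_z\in\gA_z\otimes v_z$ is inserted at $z$, and similarly at infinity. By propagation of vacua \cite[Chapter 10]{FBZ}, $\cB(\tau)$ is the usual space of conformal blocks for the modules generated by such vectors with no further relations. We use only the definition given above.
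\end{remark}

\begin{lemma}\label{lem:symmetric}
The space $\cB(\tau)$ is identified with the space of sequences $X_n\in A_n$ such that, for all $n\geq1$,
\begin{equation}\label{eq:three}
\sigma(X_n)\in\gA\otimes X_{n-1},\quad\rho(X_n)\in\gB\otimes X_{n-1},\quad\rho(X_n)\in\gC\otimes X_{n-1}.
\end{equation}
The last condition is equivalent to $\sigma(X_n)\in\gC\otimes X_{n-1}$.
\end{lemma}

\begin{proof}
We begin with an observation. Let $(P+\ga,\mathfrak{n})$ be either $(\gA_z,\cE_z^{<0})$ or $(\gC,t^{-1}\p^{-1}\cF_0)$. Let $u=1+\sum_iv_im_i$, where $v_i\in V$ and $m_i$ runs over the monomials in $\mathfrak{n}$. If $X\in(P+\ga)\otimes v$, then
$$\ell(uX-X)=\sum_im_i\,\ell(v_iX).$$
Each $\ell(v_iX)$ lies in $\C P+\ga$. By stability, each term of the sum lies in $\ga$, and $\ga$ is closed. So $uX\in(P+\ga)\otimes v$. The same argument applies to $Xu$.

By Theorem \ref{thm:phase}, the expansion of $\Omega^{\pm1}$ at any point $t=z$ is such an element $u$ for $\gA_z$, and its expansion at $t=\infty$ is such an element for $\gC$. Hence, for $X_n\in A_n$, condition (1) is equivalent to $\sigma(X_n)\in\gA_z\otimes X_{n-1}$ for all $z$. This is the first condition in \eqref{eq:three}. In the same way, the two conditions involving $\gC$ are equivalent.

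For a block, $X_n$ lies in $A_n(\{p\neq0\})$ by Theorem \ref{thm:dual}. By (1) it has poles only on the diagonals, so it lies in $A_n$, and \eqref{eq:three} holds. Conversely, a sequence satisfying \eqref{eq:three} satisfies (1) and (2). By (1), the sequence $\sL_n=\prod_ip(t_i)^{-1}X_n$ is monic of order $N$. It comes from a correlation system by Theorem \ref{thm:dual}.
\end{proof}

\begin{thm}\label{thm:fourier}
Let $\kappa\neq0$, and let $\tau$ be a type of bidegree $(M,N)$. Then $X_n\mapsto\phi(X_n)$ is an isomorphism
$$\cB(\tau)\cong\cB(\phi\tau)$$
between a space of conformal blocks of $\cW_N$ and a space of conformal blocks of $\cW_M$. It preserves $\langle1\rangle$.
\end{thm}

\begin{proof}
Apply $\phi\otimes\phi$ to the conditions of Lemma \ref{lem:symmetric}, using $\sigma$ in the third one. By \eqref{eq:swap}, we obtain exactly the conditions \eqref{eq:three} for the sequence $\phi(X_n)$ and the type $\phi\tau$.
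\end{proof}

\subsection{Examples}
Fuchsian types are treated in Section \ref{sec:mc}. Here are two irregular examples.

First, let $p$ and $q$ be monic polynomials of degrees $M$ and $N$ with simple roots. For any polynomials $p_1$ and $q_1$, take $\gC=t^M\p^N\cF_0$ and
\begin{align*}
\gA&=p\,\p^N+(p_1+p\,\C[t])\,\p^{N-1}+\cE^{<N-1},\\
\gB&=t^Mq(\p)+t^{M-1}(q_1(\p)+q(\p)\,\C[\p])+O(t^{M-2}).
\end{align*}
At each root of $p$, all the $U_k$ have at most simple poles and $U_1$ has a prescribed residue. This is a minimal semi-degenerate field. At infinity there is an irregular singularity with exponential factors $e^{wt}$, where $q(w)=0$. Theorem \ref{thm:fourier} exchanges the $M$ positions with the $N$ numbers $-w$. It is a $\cW$-algebra version of Harnad duality \cite{Ha}.

Second, give $t$ weight $N$ and $\p$ weight $M$. Let $P\in A_1$ be $\p^N-t^M$ plus terms of lower weight. Let $\mathfrak{c}$ consist of the elements of $t^M\p^N\cF_0$ of weight less than $MN-M-N$, and take
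$$\gA=P+\cE^{<N},\qquad\gB=P+O(t^{M-1}),\qquad\gC=P+\C\,t^{-1}\p^{-1}P+\mathfrak{c}.$$
A differential operator lies in $\gC$ if and only if it lies in $P+\mathfrak{c}$. So a block is a system on $\A^1$ in which the coefficient of $t^i$ in $U_{N-j}(t)$ is a prescribed scalar whenever $N(i+1)+M(j+1)\geq MN$. This is the Whittaker condition of the $(A_{N-1},A_{M-1})$ Argyres-Douglas theory, and Theorem \ref{thm:fourier} exchanges $M$ and $N$. Compare \cite{LS} for the role of the Fourier transform in the corresponding duality of quantum curves.

\section{The connection}\label{sec:conn}

Let $z=(z_1,\dots,z_r)$ vary in a simply connected open subset of $(\A^1)^{(r)}$, and let $p=\prod_i(t-z_i)^{n_i}$. Consider a family of blocks such that each $X_n$ is a holomorphic function of $z$ with values in a finite-dimensional subspace of $A_n$. As usual, the family is called \emph{horizontal} if
\begin{equation}\label{eq:hor}
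\frac{\p}{\p z_i}\langle\cdots\rangle=\Res_{t=z_i}\langle T(t)\cdots\rangle,\qquad i=1,\dots,r.
\end{equation}
It is enough to impose this on correlation functions of the generators.

Choose $P=p\,(\p^N+u_1\p^{N-1}+u_2\p^{N-2}+\cdots)$ in $\gA$, and put
$$\eta_i(P)=\Res_{t=z_i}\big(\tfrac12u_1^2-u_2\big).$$
For a pseudodifferential operator $Z$, let $\res_iZ$ be the residue at $z_i$ of the coefficient of $\p^{-2}$.

\begin{lemma}\label{lem:conn}
Assume that $\langle(U_1(t)-u_1(t))\cdots\rangle$ is regular at each $z_i$. Then the family is horizontal if and only if, for all $i$ and $n$,
\begin{equation}\label{eq:conn}
\kappa\,\frac{\p X_n}{\p z_i}=\eta_i(P)\,X_n-\res_i\big(P^{-1}\sigma(X_{n+1})\big).
\end{equation}
\end{lemma}

\begin{proof}
In this proof the variables of $X_{n+1}$ are $t,t_1,\dots,t_n$. Put $\tilde U_k=U_k-u_k$, and
$$\langle a\rangle_n=\prod_jp(t_j)\,\langle a(t)L(t_1,\p_1)\cdots L(t_n,\p_n)\rangle.$$
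A direct expansion gives
$$P^{-1}X_{n+1}=X_n+\langle\tilde U_1\rangle_n\,\p^{-1}+\Big(\langle\tilde U_2\rangle_n-u_1\langle\tilde U_1\rangle_n-N\frac{\p}{\p t}\langle\tilde U_1\rangle_n\Big)\p^{-2}+\cdots.$$
The function $\langle(\tilde U_1(s)\tilde U_1(t)-N\kappa(s-t)^{-2})\cdots\rangle$ has no pole along $s=t$, $s=z_i$ or $t=z_i$. So $\langle:\!\tilde U_1\tilde U_1\!:\rangle_n$ is regular at $z_i$, and \eqref{eq:T} yields
\begin{equation}\label{eq:resT}
\kappa\Res_{t=z_i}\langle T\rangle_n=\eta_i(P)X_n-\res_i(P^{-1}X_{n+1}).
\end{equation}

Next, by Theorem \ref{thm:phase},
$$P^{-1}\sigma(X_{n+1})=(P^{-1}\Omega^{-1}P)\,(P^{-1}X_{n+1})\,\Omega.$$
The first factor is $1-\omega_1\p^{-1}+(\omega_1p'/p+f)\p^{-2}+\cdots$, with $f$ regular at $z_i$. In all three factors the coefficient of $\p^{-1}$ is regular at $z_i$, and so is $\omega_2$. Hence
\begin{equation}\label{eq:shift}
\res_i\big(P^{-1}\sigma(X_{n+1})\big)=\res_i(P^{-1}X_{n+1})+\kappa n_i\sum_j\frac{1}{t_j-z_i}\,X_n.
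\end{equation}
Finally,
$$\frac{\p X_n}{\p z_i}=\prod_jp(t_j)\,\frac{\p\sL_n}{\p z_i}-n_i\sum_j\frac1{t_j-z_i}\,X_n.$$
Together with \eqref{eq:resT} and \eqref{eq:shift}, this shows that \eqref{eq:hor} and \eqref{eq:conn} are equivalent.
\end{proof}

In terms of $\hat X_n=\phi(X_n)$, equation \eqref{eq:conn} becomes
\begin{equation}\label{eq:dualconn}
\kappa\,\frac{\p\hat X_n}{\p z_i}=\eta_i(P)\,\hat X_n-\res_i\big(P^{-1}(\phi^{-1}\otimes1)\rho(\hat X_{n+1})\big).
\end{equation}
Thus the Fourier transform turns the insertion of $L_{-1}$ at $z_i$ into the insertion of a scalar plus a finite linear combination of modes of the generators of $\cW_M$ at infinity.

\section{Middle convolution}\label{sec:mc}

\subsection{Riemann schemes}
Put $[u]_m=u(u-1)\cdots(u-m+1)$, and $[u]_m=1$ for $m\leq0$. Fix distinct points $z_1,\dots,z_r\in\A^1$, and let $z_0=\infty$. A \emph{Riemann scheme} $\sS$ of rank $N$ assigns to each $z_i$ a finite list of pairs $(\alpha_{i,a},m_{i,a})$, $a\geq1$, where
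$$\alpha_{i,a}\in\C,\qquad m_{i,a}\in\Z_{\geq0},\qquad\sum_am_{i,a}=N.$$
Let $x$ be the local coordinate $t-z_i$, or $1/t$ if $i=0$, and put $\vt=x\p_x$. Following \cite{Os}, we say that an operator $L$ of order at most $N$ \emph{has these exponents at $z_i$} if $(t-z_i)^NL$, or $t^NL$ when $i=0$, has the form
\begin{equation}\label{eq:oshima}
\sum_{k\geq0}x^kf_k(\vt),\qquad\text{with $f_k$ divisible by }\prod_a[\vt-\alpha_{i,a}]_{m_{i,a}-k}.
\end{equation}
The series \eqref{eq:oshima} form a bimodule over $\C[[x]]$, because $[u]_{m-1}$ divides both $[u]_m$ and $[u+1]_m$.

Let $\cB(\sS)$ be the space of correlation systems for $\cW_N$ on $\A^1\setminus\{z_1,\dots,z_r\}$ such that every $\sL_n$, as an operator in $t_1$, has the given exponents at all the $z_i$. Since $L$ is monic, the condition for $k=0$ says that a highest weight vector of a given weight is inserted at $z_i$. If all $m_{i,a}\leq1$ there is no other condition, and we have a Verma module. In general the conditions for $k\geq1$ are null vector relations of a semi-degenerate field \cite{FaL,KMST}. The partition $(N-1,1)$ gives the minimal semi-degenerate field.

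Conjugating $\sL_n$ by $\prod_j(t_j-z_i)^\alpha$ adds $\alpha$ to the exponents at $z_i$ and subtracts it from those at infinity. By Theorem \ref{thm:dual}, this \emph{twist} is an isomorphism between the corresponding spaces of blocks. It shifts $U_1$ by a scalar function, and so affects only the Heisenberg factor of $\cW_N$. We may therefore assume that $\alpha_{i,1}=0$ for $i\geq1$. Define
$$\mu=\alpha_{0,1}-1,\qquad n_i=N-m_{i,1},\qquad M=\sum_{i=1}^rn_i,\qquad d=m_{0,1}+N-M.$$
The \emph{middle convolution} of $\sS$ is the scheme $\sS'$ of rank $N'=N-d$ with the following pairs, where $a\geq2$:
\begin{align*}
\text{at }z_i,\ i\geq1:&\qquad(0,\ m_{i,1}-d),&&(\alpha_{i,a}+\mu,\ m_{i,a}),\\
\text{at }\infty:&\qquad(1-\mu,\ m_{0,1}-d),&&(\alpha_{0,a}-\mu,\ m_{0,a}).
\end{align*}
We call this step \emph{admissible} if $N'\geq1$, if $m_{i,1}\geq d$ for all $i\geq0$, and if it is nonresonant. The last condition means that none of $\mu$, $\alpha_{i,a}$, $\alpha'_{i,a}$, for $i\geq0$ and $a\geq2$, is an integer.

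\begin{thm}\label{thm:mc}
Let $\kappa\neq0$, and let $\sS'$ be an admissible middle convolution of $\sS$. Put $p=\prod_{i\geq1}(t-z_i)^{n_i}$.
\begin{enumerate}
\item There is an isomorphism $\cB(\sS)\cong\cB(\sS')$ between blocks of $\cW_N$ and blocks of $\cW_{N-d}$, given by
\begin{equation}\label{eq:mc}
X_n'=Y_n^{-d-\mu}\,X_n\,Y_n^{\mu}.
\end{equation}
\item Let the $z_i$ vary with the exponents fixed. Then a family $(X_n)$ is horizontal if and only if the family
$$\prod_{1\leq i<j\leq r}(z_i-z_j)^{-(d+\mu)n_in_j/\kappa}\,X_n'$$
is horizontal.
\end{enumerate}
\end{thm}

Since $\phi(Y_n)=\prod_j(-t_j)$, formula \eqref{eq:mc} is to be read as $\phi(X'_n)=\gamma_n(\phi(X_n))$, where
$$\gamma_n(Z)=\prod_j(-t_j)^{-d}\,t_j^{-\mu}\cdot Z\cdot\prod_jt_j^{\mu}.$$

\subsection{Riemann schemes as types}
Let $x=t-z$ and $\vt=x\p$. Fix an integer $e\geq0$ and pairs $(\alpha_a,m_a)$ with $\alpha_a\notin\Z$. Put
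$$m=\sum_am_a,\qquad D_k=\prod_a[\vt-\alpha_a]_{m_a-k}.$$
Every element of $\cE_z$ is uniquely a sum $\sum_k\p^{e-k}\chi_k(\vt)$ with polynomials $\chi_k$. Let $\Lambda_z(e;\alpha_a,m_a)$ consist of the elements of order at most $e+m$ such that $\chi_k=0$ for $k<0$, and $D_k$ divides $\chi_k$ for $k\geq0$.

\begin{lemma}\label{lem:lattice}
The space $\Lambda=\Lambda_z(e;\alpha_a,m_a)$ has the following properties.
\begin{enumerate}
\item It is a bimodule over $\cE_z^{<1}$. It contains $\cE_z^{<e-m}$ and an element with leading term $x^m\p^{e+m}$. For its elements of order less than $e+m$, the coefficient of $\p^{e+m-1}$ is divisible by $x^m$.
\item An operator $L\in\C((x))[\p]$ of order at most $e+m$ has the exponents $(0,e)$, $(\alpha_a,m_a)$ at $z$ if and only if $x^mL\in\Lambda$.
\item $\p^{-d-\mu}\Lambda\,\p^\mu=\Lambda_z(e-d;\alpha_a+\mu,m_a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
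We have $\chi(\vt)\p^{-1}=\p^{-1}\chi(\vt+1)$, and $D_{k+1}(\vt)$ divides both $D_k(\vt)$ and $D_k(\vt+1)$. So the divisibility conditions are preserved under multiplication on either side by $\p^{-1}$, by $\vt$, and hence by $x=\vt\p^{-1}$. They are empty for $k\geq m$. The element $\p^eD_0$ has the required leading term. An element of smaller order has $\chi_0=0$, and the terms with $k\geq1$ contribute multiples of $x^m$ to the coefficient of $\p^{e+m-1}$. This proves (1).

For (2), write $x^mL=\sum_{k\in\Z}x^{k-e}f_k(\vt)$. For $j\geq0$ we have
$$\p^j=x^{-j}[\vt]_j,\qquad x^j=\p^{-j}[\vt+j]_j.$$
So $x^mL$ lies in $\cE_z$ if and only if $[\vt]_{e-k}$ divides $f_k$ for all $k$. In that case $\chi_k=f_k/[\vt]_{e-k}$ for $k\leq e$, and $\chi_k=[\vt+k-e]_{k-e}f_k$ for $k>e$. The claim follows, since $D_k$ has no integer roots.

Part (3) follows from $\p^{-\mu}\vt\,\p^\mu=\vt-\mu$.
\end{proof}

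Given $\sS$ as in Theorem \ref{thm:mc}, let $\gA$ be the set of elements of $\cE$ with leading term $p\,\p^N$ which lie in
$$\Lambda_{z_i}(m_{i,1};\alpha_{i,a},m_{i,a})_{a\geq2},\qquad i=1,\dots,r.$$
Let $\phi\gB$ be the set of elements of $\cE$ with leading term $(-t)^N\p^M$ which lie in
$$\Lambda_0(M-N;\alpha_{0,a}-1,m_{0,a})_{a\geq1}.$$
Here $M-N=m_{0,1}-d\geq0$. By Lemma \ref{lem:lattice}(1) and the Chinese remainder theorem, $\gA$ and $\phi\gB$ are boundary conditions, and their closures are given by the same local conditions. With $\gC=t^M\p^N\cF_0$, we obtain a type $\tau_\sS$.

\begin{lemma}\label{lem:scheme}
We have $\cB(\sS)=\cB(\tau_\sS)$.
\end{lemma}

\begin{proof}
At the finite points this is Lemma \ref{lem:lattice}(2). At infinity we have $\vt=-t\p$, and $p/t^M$ is a unit. So $L$ has the given exponents if and only if
$$pL=\sum_{k\geq0}t^{M-N-k}f_k(-t\p),$$
with $f_k$ as in \eqref{eq:oshima}. Applying $\phi$ gives $\sum_k\p^{M-N-k}f_k(t\p+1)$. As $\deg f_k\leq N$, this has order at most $M$. When $L$ is monic, its leading term is $(-t)^N\p^M$. So the condition at infinity is the one given by $\gB$. The condition given by $\gC$ is then automatic.
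\end{proof}

\subsection{Proof of Theorem \ref{thm:mc}}
The schemes $\sS$ and $\sS'$ have the same $p$ and $M$. By Lemma \ref{lem:scheme} and Theorem \ref{thm:fourier}, $\cB(\sS)$ is isomorphic to $\cB(\phi\tau_\sS)$. By Lemma \ref{lem:lattice}(2), this is the space of correlation systems for $\cW_M$ on $\A^1\setminus\{0\}$ which satisfy the condition $\phi\gA$ at infinity and have the exponents
$$(0,\ M-N),\qquad(\mu,\ m_{0,1}),\qquad(\alpha_{0,a}-1,\ m_{0,a})_{a\geq2}$$
at $0$. Similarly, $\cB(\sS')$ is isomorphic to the space of systems for $\cW_M$ which satisfy $\phi\gA'$ at infinity and have the exponents
$$(0,\ m_{0,1}),\qquad(-\mu,\ M-N),\qquad(\alpha_{0,a}-1-\mu,\ m_{0,a})_{a\geq2}$$
at $0$. Here we used $M-N'=m_{0,1}$.

The twist by $\prod_jt_j^{-\mu}$ carries the first list of exponents to the second. The polynomials which clear the poles are $(-t)^N$ and $(-t)^{N-d}$, so this twist sends $\hat X_n$ to $\gamma_n(\hat X_n)$. It acts on expansions at $t=\infty$ by $\gamma_1\otimes\gamma_{n-1}$. By Lemma \ref{lem:lattice}(3),
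$$\gamma_1(\phi\gA)=\phi(\p^{-d-\mu}\gA\,\p^\mu)=\phi\gA'.$$
So the conditions at infinity correspond as well. This proves (1).

For (2), the hypothesis of Lemma \ref{lem:conn} holds by the last assertion of Lemma \ref{lem:lattice}(1). Put $\nu=-d-\mu$. Choose $P\in\gA$, and let $P'=\p^\nu P\p^\mu\in\gA'$. If $Z=P^{-1}(\phi^{-1}\otimes1)\rho(\hat X_{n+1})$, then the corresponding operator for $P'$ and $\hat X'_{n+1}$ is
$$Z'=(1\otimes\gamma_n)(\p^{-\mu}Z\p^\mu).$$
Conjugation by $\p^\mu$ changes the coefficients of $Z$ by total derivatives, so $\res_iZ'=\gamma_n(\res_iZ)$. Since $\gamma_n$ does not depend on $z$, the equations \eqref{eq:dualconn} for $\sS$ and $\sS'$ differ only in the scalars $\eta_i$.

To compare these, put $w=p'/p$. Passing from $P$ to $P'$ replaces $u_1$ and $u_2$ by
$$u_1+\nu w,\qquad u_2+\nu\Big(\frac{du_1}{dt}+wu_1\Big)+\binom{\nu}{2}\Big(\frac{dw}{dt}+w^2\Big).$$
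Therefore
$$\eta_i(P')-\eta_i(P)=\frac\nu2\Res_{t=z_i}w^2=\nu\sum_{j\neq i}\frac{n_in_j}{z_i-z_j}.$$
This is $\kappa$ times the logarithmic derivative in $z_i$ of the factor in (2). \qed

\section{Dualities between $\cW$-algebras of different ranks}\label{sec:app}

\subsection{Minimal semi-degenerate fields}
Let $N,K\geq1$ and $r=N+K-1$. Let $\sS_N(\alpha,\mu)$ be the scheme with the pairs $(0,N-1)$, $(\alpha_i,1)$ at $z_i$ for $1\leq i\leq r$, and the pairs $(1+\mu,N-1)$, $(\alpha_0,1)$ at infinity. It describes $N+K$ minimal semi-degenerate fields. Here $n_i=1$ and $d=N-K$, so Theorem \ref{thm:mc} gives the following.

\begin{cor}\label{cor:NK}
Put $\alpha_i'=\alpha_i+\mu$ for $i\geq1$, and $\alpha_0'=\alpha_0-\mu$. Assume that none of $\mu$, $\alpha_i$, $\alpha_i'$ is an integer. Then for every $\kappa\neq0$,
$$\cB(\sS_N(\alpha,\mu))\cong\cB(\sS_K(\alpha',-\mu)).$$
Horizontal families correspond bijectively, and their functions $\langle1\rangle$ are related by
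$$\langle1\rangle_{\cW_N}=\prod_{1\leq i<j\leq r}(z_i-z_j)^{(N-K+\mu)/\kappa}\,\langle1\rangle_{\cW_K}.$$
\end{cor}

For $K=2$, all modules on the right are Verma modules for the product of the Heisenberg and Virasoro algebras. So the $\cW_N$ blocks of $N+2$ minimal semi-degenerate fields are Virasoro $(N+2)$-point blocks, up to an elementary factor.

\subsection{Weyl group symmetry}
The multiplicities $m_{i,a}$ define an element of the root lattice of a star-shaped Kac-Moody algebra. Middle convolution acts on it as the reflection at the central node, and exchanges of adjacent pairs at a point act as the other simple reflections \cite{CB,Os}. Call two schemes \emph{equivalent} if they are joined by a chain of twists, permutations of pairs, insertions or deletions of pairs of multiplicity zero, and admissible middle convolutions. Nonresonance holds whenever no difference of two exponents at one point, and no sum of one exponent from each point, is an integer.

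\begin{cor}\label{cor:weyl}
Equivalent Riemann schemes have isomorphic spaces of conformal blocks. The isomorphism is a composite of twists and maps \eqref{eq:mc}.
\end{cor}

For three points with the partitions
$$(1^3,1^3,1^3),\qquad(2^2,1^4,1^4),\qquad(3^2,2^3,1^6),$$
we have $d=0$ for every ordering of the pairs. The above operations then act on the exponents, taken modulo twists and subject to the Fuchs relation, through the Weyl groups of $E_6$, $E_7$ and $E_8$. For nonresonant exponents, Corollary \ref{cor:weyl} lifts each reflection to the three-point blocks of $\cW_3$, $\cW_4$ and $\cW_6$, respectively.

\subsection{Rigid schemes}
By Katz's algorithm \cite{Ka,Os}, the scheme of an irreducible rigid Fuchsian equation with generic exponents is equivalent to the scheme $\sS_1$ of rank one with all exponents zero.

\begin{cor}
Suppose that $\sS$ is equivalent to $\sS_1$. Then $\cB(\sS)$ is spanned by one block. Its operators $\sL_n$ are obtained from $Y_n$ by a fixed sequence of left and right multiplications by powers of $Y_n$ and of the $\prod_j(t_j-z_i)$. The exponents in this sequence do not depend on $n$.
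\end{cor}

\begin{proof}
By Corollary \ref{cor:weyl}, it suffices to show that $(Y_n)$ spans $\cB(\sS_1)$. It lies in this space by \eqref{eq:Y}. Suppose that a block in $\cB(\sS_1)$ has $\sL_{n-1}=0$. Then $\sL_n\in A_n$ has order zero, so it is a polynomial. It is $O(t_1^{-2})$ at infinity, so it vanishes. Hence a block is determined by $\sL_0$.
\end{proof}

In other words, the formula of \cite{Os} that builds a rigid differential operator from $\p$ also gives all of its quantum correlation functions. One replaces $\p$ by $Y_n$, and $t-z_i$ by $\prod_j(t_j-z_i)$.

\begin{thebibliography}{KMST}

\bibitem[AM]{AM} T. Arakawa and A. Molev, \emph{Explicit generators in rectangular affine $\cW$-algebras of type $A$}, Lett. Math. Phys. 107 (2017), 47--59.

\bibitem[BEG]{BEG} Yu. Berest, P. Etingof and V. Ginzburg, \emph{Cherednik algebras and differential operators on quasi-invariants}, Duke Math. J. 118 (2003), 279--337.

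\bibitem[CV]{CV} O. Chalykh and A. Veselov, \emph{Commutative rings of partial differential operators and Lie algebras}, Comm. Math. Phys. 126 (1990), 597--611.

\bibitem[CB]{CB} W. Crawley-Boevey, \emph{On matrices in prescribed conjugacy classes with no common invariant subspace and sum zero}, Duke Math. J. 118 (2003), 339--352.

\bibitem[Eb]{Eb} L. Eberhardt, \emph{Notes on crossing transformations of Virasoro conformal blocks}, arXiv:2309.11540.

\bibitem[Et]{Et} P. Etingof, \emph{Cherednik and Hecke algebras of varieties with a finite group action}, Mosc. Math. J. 17 (2017), 635--666.

\bibitem[EG]{EG} P. Etingof and V. Ginzburg, \emph{Symplectic reflection algebras, Calogero-Moser space, and deformed Harish-Chandra homomorphism}, Invent. Math. 147 (2002), 243--348.

\bibitem[FaL]{FaL} V. Fateev and A. Litvinov, \emph{Correlation functions in conformal Toda field theory I}, JHEP 11 (2007), 002.

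\bibitem[FL]{FL} V. Fateev and S. Lukyanov, \emph{The models of two-dimensional conformal quantum field theory with $Z_n$ symmetry}, Internat. J. Modern Phys. A 3 (1988), 507--520.

\bibitem[FBZ]{FBZ} E. Frenkel and D. Ben-Zvi, \emph{Vertex algebras and algebraic curves}, 2nd ed., Math. Surveys Monogr. 88, Amer. Math. Soc., 2004.

\bibitem[GR]{GR} D. Gaiotto and M. Rap\v{c}\'ak, \emph{Miura operators, degenerate fields and the M2-M5 intersection}, arXiv:2012.04118.

\bibitem[GRZ]{GRZ} D. Gaiotto, M. Rap\v{c}\'ak and Y. Zhou, \emph{Deformed double current algebras, matrix extended $\cW_\infty$ algebras, coproducts, and intertwiners from the M2-M5 intersection}, arXiv:2309.16929.

\bibitem[Ha]{Ha} J. Harnad, \emph{Dual isomonodromic deformations and moment maps to loop algebras}, Comm. Math. Phys. 166 (1994), 337--365.

\bibitem[ILT]{ILT} N. Iorgov, O. Lisovyy and Yu. Tykhyy, \emph{Painlev\'e VI connection problem and monodromy of $c=1$ conformal blocks}, arXiv:1308.4092.

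\bibitem[KMST]{KMST} S. Kanno, Y. Matsuo, S. Shiba and Y. Tachikawa, \emph{$N=2$ gauge theories and degenerate fields of Toda theory}, Phys. Rev. D 81 (2010), 046004.

\bibitem[Ka]{Ka} N. Katz, \emph{Rigid local systems}, Ann. of Math. Stud. 139, Princeton Univ. Press, 1996.

\bibitem[L]{L} A. Linshaw, \emph{Universal two-parameter $\cW_\infty$-algebra and vertex algebras of type $\cW(2,3,\dots,N)$}, Compos. Math. 157 (2021), 12--82.

\bibitem[LS]{LS} M. Luu and A. Schwarz, \emph{Fourier duality of quantum curves}, arXiv:1504.01582.

\bibitem[Ma]{Ma} B. Malgrange, \emph{\'Equations diff\'erentielles \`a coefficients polynomiaux}, Progr. Math. 96, Birkh\"auser, 1991.

\bibitem[MP]{MP} V. Mitev and E. Pomoni, \emph{Toda 3-point functions from topological strings}, arXiv:1409.6313.

\bibitem[NZ]{NZ} F. Nieri and Y. Zenkevich, \emph{Quiver $W_{\epsilon_1,\epsilon_2}$ algebras of 4d $\mathcal{N}=2$ gauge theories}, arXiv:1912.09969.

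\bibitem[Os]{Os} T. Oshima, \emph{Fractional calculus of Weyl algebra and Fuchsian differential equations}, MSJ Memoirs 28, 2012; arXiv:1102.2792.

\bibitem[Pr]{Pr} T. Proch\'azka, \emph{Instanton $R$-matrix and $W$-symmetry}, arXiv:1903.10372.

\bibitem[Ra]{Ra} E. Rains, \emph{Elliptic double affine Hecke algebras}, SIGMA 16 (2020), 111.

\bibitem[Re]{Re} G. Rembado, \emph{Symmetries of the simply-laced quantum connections and quantisation of quiver varieties}, arXiv:1905.07713.

\bibitem[TV]{TV} V. Tarasov and A. Varchenko, \emph{Duality for Knizhnik-Zamolodchikov and dynamical equations}, Acta Appl. Math. 73 (2002), 141--154.

\bibitem[We]{We} H. Weyl, \emph{The classical groups}, Princeton Univ. Press, 1946.

\end{thebibliography}

\end{document}
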